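\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\II}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\p}{\mathfrak p}
\newcommand{\hh}{\mathfrak h}
\newcommand{\dd}{\mathfrak d}
\newcommand{\er}{\mathsf e}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Brun}{Brun}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\sgn}{sgn}

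\begin{document}
\title{Non-vanishing in radical extensions of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\rho$ be a geometrically irreducible Galois representation of a global function field $F$, and let $d$ be prime to the characteristic. We study the new zeroes that the $L$-function of $\rho$ acquires at a given point over the fields $F(f^{1/d})$. If $d$ is a prime power, then for $100\%$ of $f$ the only new zeroes are simple zeroes of twists forced by root numbers. For arbitrary $d$ this holds for a positive proportion of the fields ordered by genus, and for $100\%$ of them as regards the faithful twists. The constant field is fixed, the extensions need not be Galois, local conditions are allowed, and nothing is assumed about the wild ramification or the residual image of $\rho$.
\end{abstract}
\maketitle

\section{Introduction}

One expects that in a natural family of twists almost every $L$-function vanishes at a given point to the least order that its functional equation permits. Over a function field there are two limits in which to test this: the constant field may grow, or the conductor may grow. Monodromy methods govern the first. This paper is about the second.

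Let $F$ be a global function field of characteristic $p$ with constant field $\F_q$. Let $\rho$ be a geometrically irreducible $\ell_0$-adic representation of its Galois group, $\ell_0\ne p$, unramified outside a finite non-empty set $S$ of places. Fix $d>1$ prime to $p$ and $s_0\in\C$. The quotient
\begin{equation}\label{eq:ratio}
\frac{L(\rho,F(f^{1/d}),s)}{L(\rho,F,s)}=\prod_{o\neq\{0\}}L(\rho\otimes\sigma_{o,f},s)
\end{equation}
is a product of twists indexed by the orbits $o$ of multiplication by $q$ on $\Z/d\Z$. Ulmer \cite[Theorem~5.2]{U} proved that some $f$ satisfying given local conditions makes each factor non-zero at $s_0$, apart from listed exceptional cases where the zero is at most simple. He assumes that $\rho$ is tame or that $p$ is large compared with $\deg\rho$, and he first replaces $\F_q$ by an extension of large degree. In \cite[\S1]{U} he asks whether such $f$ exist over $F$ itself, and whether they form a positive proportion as the conductor grows.

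Fix a class $u_v\in F_v^\times/F_v^{\times d}$ for each $v\in S$. Call $f\in F^\times/F^{\times d}$ \emph{admissible} if it has these local classes and if $d$ and the valuations $v(f)$, $v\notin S$, have no common factor. In Section~\ref{s:forced} we define $\nu_o(f)\in\{0,1\}$, which is $1$ exactly when a root number forces $L(\rho\otimes\sigma_{o,f},s_0)=0$. It is $0$ unless $o=-o$ and $\rho$ is geometrically self-dual. Say that $f$ is \emph{minimal for $o$} if
\[
\ord_{s=s_0}L(\rho\otimes\sigma_{o,f},s)=\nu_o(f),
\]
and \emph{minimal} if this holds for all $o\ne\{0\}$.

\begin{thm}\label{thm:primepower}
Let $d$ be a prime power. There is a $\delta>0$ such that, among the admissible $f$ for which the places outside $S$ ramified in $F(f^{1/d})$ have total degree at most $n$, all but a proportion $O(n^{-\delta})$ are minimal. The same holds among those $f$ which are moreover squarefree outside $S$.
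\end{thm}

\begin{thm}\label{thm:genus}
Let $d$ be any integer prime to $p$, and consider the admissible $f$ for which $F(f^{1/d})$ has genus at most $n$.
\begin{enumerate}
\item All but a proportion $O(n^{-\delta})$ are minimal for every orbit $o\subset(\Z/d\Z)^\times$.
\item The proportion of minimal $f$ is bounded away from $0$ as $n\to\infty$.
\end{enumerate}
\end{thm}

Thus neither the constant field extension nor the tameness hypothesis is needed. For instance, if $\rho$ is not geometrically self-dual, then \eqref{eq:ratio} is non-zero at $s_0$ for infinitely many $f$ with any prescribed local behavior, and for almost all $f$ when $d$ is a prime power. One cannot replace ``almost all'' by ``all but finitely many'' \cite{Li}. We do not obtain density one in the orderings of Theorem~\ref{thm:primepower} when $d$ has two distinct prime factors.

The closest earlier results concern trivial $\rho$, $d=2$ and $s_0=1/2$. There Koymans, Pagano and Shusterman \cite{KPS} proved $100\%$ non-vanishing for $F=\F_q(T)$, $q\equiv1\pmod8$ and $f$ of odd degree, and Shen \cite{Shen} proved it for every $F$ of odd characteristic. The corresponding statement at an arbitrary point of the critical line is Conjecture~1 of \cite{KPS}; it is a special case of Theorem~\ref{thm:primepower}. For Kummer characters of higher order, David, Florea and Lal\'\i n \cite{DFL} obtain a positive proportion. Homological stability gives results for large $q$ \cite{ELS,EL,LL}.

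Here is what the theorems give for elliptic curves.

\begin{thm}\label{thm:elliptic}
Let $E$ be a non-isotrivial elliptic curve over $F$ with good reduction outside $S$, and order $f$ as in Theorem~\ref{thm:primepower}.
\begin{enumerate}
\item Let $d$ be a power of an odd prime $\ell\ne p$, and suppose $q$ has odd order modulo $\ell$. For almost all admissible $f$, the analytic ranks of $E$ over $F$ and $F(f^{1/d})$ agree. If the rank conjecture of Birch and Swinnerton-Dyer holds for $E/F$, it holds over these fields.
\item Let $p$ be odd, and suppose $E/F$ has analytic rank at most $1$ and a place $\infty$ of split multiplicative reduction. Then $E$ has analytic rank $1$ over almost all quadratic extensions of $F$ in which $\infty$ does not split and the other bad places split.
\end{enumerate}
\end{thm}

Our strategy descends from Smith's \cite{Smith}: one varies the prime factors of $f$ in a product of sets, takes differences over cubes, and shows that the obstruction to lifting a Selmer class equidistributes. Repeated use of the Cauchy--Schwarz inequality in this setting is due to Koymans and Smith; see \cite[\S1.2]{KPS}. Cocycles on a free group common to all twists appear in \cite{Shen}. The difficulty with diagonal pairings at the prime $2$, which we meet in Lemma~\ref{lem:split}, was overcome for quadratic characters in \cite{KPS} by other means. We also use presentations in the manner of Koch \cite{Koch} and Fox's calculus \cite{Fox}, guided by the analogy with Milnor's link invariants \cite{Mor}. The new ingredient is a formula for the variation of the obstruction, derived from a single identity among relations. It holds for any lattice, and it makes it unnecessary to know the distribution of the residual Selmer group.

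Section~\ref{s:simple} describes the method in an example. Sections~\ref{s:prelim}--\ref{s:statement} lead to the main technical theorem. Section~\ref{s:boxes} cuts the family into boxes, and Section~\ref{s:relations} presents the Galois groups on a box and defines the obstruction. Section~\ref{s:brunnian} is pure group theory, and Section~\ref{s:equi} deduces equidistribution from it. The proofs are completed in Sections~\ref{s:end} and~\ref{s:elliptic}.

\section{The simplest case}\label{s:simple}

This section is only a guide and is not used later. Take $F=\F_q(T)$ with $q\equiv1\pmod3$, $\rho$ trivial, $d=3$, and $f$ squarefree of degree $n$. A zero at $s_0$ gives a non-trivial Galois cocycle with values in a $3$-adic character. Let the roughly $\log n$ prime factors of $f$ vary with fixed degrees. The relevant Galois groups are quotients of one free group, so the cocycles are the solutions of a linear system of size about $\log n$ whose coefficients depend on $f$.

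Put $\lambda=\zeta_3-1$. A word which becomes trivial whenever one of $j$ inertia generators is erased is sent by every cocycle to a multiple of $\lambda^{j-1}$. So, to a precision a little below $\lambda^j$, the system is determined by functions each of which ignores one of $j$ given primes. Just beyond that precision, the obstruction to lifting a solution depends in addition on the Frobenius element of a single prime. The Cauchy--Schwarz inequality removes the former functions, and the Riemann hypothesis for curves gives cancellation in the latter. The number of independent solutions therefore falls geometrically as the precision rises, and it usually reaches zero well before the supply of primes is exhausted.

\section{Preliminaries on $L$-functions}\label{s:prelim}

\subsection{Input data and hypotheses}
We keep $F$, $\rho$, $S$, $d$, $(u_v)$ and $s_0$ as in the introduction. Write $G_F$ for the absolute Galois group and $G_S$ for its largest quotient unramified outside $S$. The coefficients of $\rho$ lie in $\overline\Q_{\ell_0}$, which we identify with $\C$. Euler factors are formed with geometric Frobenius elements. By \cite[VII.6]{Laf}, $\rho$ is pure of some weight $w$.

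\subsection{Base change and twisting}\label{ss:twist}
Let $o\ne\{0\}$ be an orbit, let $d_o$ be the order of its elements, and put $\mu=\mu_{d_o}$. The orbit corresponds to a $G_S$-orbit of faithful characters of $\mu$. Their span is a representation $\sigma_o$ of $\mu\rtimes G_S$. A choice of $d_o$-th root of $f$ gives a Kummer cocycle $\kappa_f:G_F\to\mu$ and a homomorphism
\[
\tilde\kappa_f:G_F\to\mu\rtimes G_S,\qquad \gamma\mapsto(\kappa_f(\gamma),\gamma).
\]
Put $\sigma_{o,f}=\sigma_o\circ\tilde\kappa_f$. Then \eqref{eq:ratio} holds \cite[\S3.2]{U}.

If $f$ is admissible, the images of the inertia groups outside $S$ generate $\mu$, so $\tilde\kappa_f$ is surjective. The $\mu$-eigenspaces of $\rho\otimes\sigma_o$ are permuted transitively, and each is irreducible under its stabilizer. Hence $\rho\otimes\sigma_{o,f}$ is irreducible. It has no geometric invariants or coinvariants, so its $L$-function is a polynomial in $q^{-s}$.

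\section{Forced zeroes}\label{s:forced}

\subsection{Root numbers}
Let $\Pi_f$ be the twist of $\rho\otimes\sigma_{o,f}$ by the character of the Weil group sending the geometric Frobenius of $\F_q$ to $q^{-s_0}$. Its $L$-function is a polynomial $L(\Pi_f,T)$ in $T=q^{s_0-s}$. Call $\Pi_f$ \emph{self-dual} if $\Pi_f\cong\Pi_f^\vee(1)$. In that case
\[
L(\Pi_f,T)=\pm T^{\deg L}L(\Pi_f,1/T).
\]
We put $\nu_o(f)=1$ if $\Pi_f$ is self-dual and the sign is $-1$, and $\nu_o(f)=0$ otherwise. The order of vanishing at $T=1$ is always at least $\nu_o(f)$, and for self-dual $\Pi_f$ it has the same parity.

Since $\tilde\kappa_f$ is surjective, self-duality can be tested on $\mu\rtimes G_S$. Restricting to the product of $\mu$ and the geometric part of $G_S$, we see that it requires $o=-o$ and $\rho$ geometrically self-dual. For $o=\{d/2\}$ the sign is analyzed in \cite[\S4.1]{U}: it is $+1$ for orthogonal $\rho$, and for symplectic $\rho$ it depends only on the classes $u_v$.

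\subsection{Zeroes forced by induction}
The further forced zeroes found in \cite[\S4.2]{U} are also accounted for by $\nu_o$. Let $\rho$ be self-dual of weight $w$, with $\sgn\rho=1$ if it is orthogonal and $-1$ if it is symplectic. Suppose $o=-o$ and $\#o>1$, and put $X=q^{((w+1)/2-s_0)\#o}$. Since $\sigma_{o,f}$ is induced from the constant extension of degree $\#o$, $\Pi_f$ is self-dual exactly when $X=\pm1$.

By \cite[\S7.1]{U}, $L(\rho\otimes\sigma_{o,f},s_0)=\det(1+\sgn(\rho)X\,{}^tB^{-1}B)$ for an invertible matrix $B$ independent of $s_0$. The eigenvalues of ${}^tB^{-1}B$ are stable under inversion and have product $1$. So $\nu_o(f)=1$ exactly when $X=-\sgn\rho$ and $B$ has odd size, which is Ulmer's condition.

\section{Statement of the main technical theorem}\label{s:statement}

Let $\EE$ be a non-empty set of non-zero elements of $\Z/d\Z$ and let $\wt:\EE\to\Z_{>0}$ be a function; put $\wt(0)=0$. Let $\FF(n)$ be the set of admissible $f$ with $v(f)\in\EE\cup\{0\}$ for all $v\notin S$ and
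\[
\hgt(f):=\sum_{v\notin S}\wt(v(f))\deg v\le n.
\]
We assume that $\FF(n)$ is non-empty for large $n$. Let $w_0$ be the least value of $\wt$ on $\EE$ and $\EE_0$ the set where it is attained.

\begin{thm}\label{thm:main}
Suppose that the image of $\EE_0$ in $\Z/d_o\Z$ generates a non-trivial $\ell$-group for some prime $\ell$. Then for some $\delta>0$ all but $O(n^{-\delta}\#\FF(n))$ elements of $\FF(n)$ are minimal for $o$.
\end{thm}

From now on $o$ and $\ell$ are fixed. Implied constants, and constants called $C_0$, depend only on the data of the theorem.

\subsection{Change of coefficients}
We may assume that $L(\rho\otimes\sigma_{o,f},s_0)=0$ for some admissible $f$, since otherwise all are minimal for $o$. Then $\Re s_0=(w+1)/2$ by \cite[3.2.3]{De}. Euler factors have no zeroes or poles on this line \cite[1.8.1]{De}, so finitely many may be ignored. Absorbing a constant twist into $s_0$, we may assume that $\det\rho$ has finite order.

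By \cite[VII.6]{Laf} there is an irreducible $\ell$-adic representation of $G_S$ with the same Euler factors as $\rho$ outside $S$. We replace $\rho$ by it. By the Chebotarev theorem this affects neither the self-duality of $\Pi_f$ nor geometric irreducibility, which says that $\rho$ is irreducible and is not isomorphic to a non-trivial constant twist of itself. Now $q^{s_0}$ is an eigenvalue of Frobenius on $\ell$-adic cohomology, hence an $\ell$-adic unit.

Thus $\Pi_f=\Pi\circ\tilde\kappa_f$, where $\Pi$ is an absolutely irreducible representation, over a finite extension of $\Q_\ell$, of $\GG=\mu\rtimes G_0$. Here $G_0$ is an $\ell$-adic Lie quotient of $G_S$, which we take large enough to act on $\mu$ and $\mu_{\ell^\infty}$. Let $\chi:\GG\to\Z_\ell^\times$ be the cyclotomic character and $\deg:\GG\to\Z_\ell$ the degree. Each $\Pi_f$ is pure of weight $-1$.

\subsection{$L$-functions and cohomology}
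Over $\Q_\ell$, $\Pi$ is a multiple of a simple module $W$. Put $W'=\Hom(W,\Q_\ell(1))$ and $\widetilde W=W\otimes\Q_\ell[\varepsilon]/(\varepsilon^2)$, where $\gamma$ acts on the second factor by $1+\deg(\gamma)\varepsilon$. The extension $\widetilde W$ of $W$ by $W$ is not split, as the trace of its class is a non-zero multiple of $\deg$. Let $\eta$ be the dimension of the space of invariant alternating forms $W\times W\to\Q_\ell(1)$. It is the same for $W'$.

Write $W_f$ for $W\circ\tilde\kappa_f$, and $H^1(W_f)$ for the cohomology of $\pi_1(U)$, where $U$ is any affine open curve on which $W_f$ is lisse.

\begin{lemma}\label{lem:coh}
Let $f$ be admissible.
\begin{enumerate}
\item No decomposition group has non-zero invariants on $W_f$ or $W'_f$.
\item $H^1(W_f)$ and $H^1(W'_f)$ have the same dimension.
\item Suppose this dimension is at most $\eta$ and $f$ is not minimal for $o$. Then it equals $\eta$, $\eta>0$, $W\cong W'$, and $H^1(\widetilde W_f)\to H^1(W_f)$ is onto. Moreover the invariant alternating forms on $\widetilde W$ have dimension $\eta$.
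\end{enumerate}
\end{lemma}

\begin{proof}
The inertia invariants of $\Pi_f$ and $\Pi_f^\vee(1)$ have weights at most $-1$ \cite[1.8.1]{De}, which gives (1). Let $\mathcal H$ be the geometric $H^1$ of the complete curve with coefficients in the middle extension of $\Pi_f$, so that $L(\Pi_f,T)=\det(1-T\,Fr\mid\mathcal H)$. By the same reference, $H^1(\overline U,\Pi_f)/\mathcal H$ has weights at least $1$. Hence $H^1(\Pi_f)=\mathcal H^{Fr}$, and Poincar\'e duality gives (2).

In (3) we have $L(\Pi_f,1)=0$, so $H^1(W_f)$ is a non-zero vector space over $\End W$. Since $\eta\le\dim\End W$, it is a line, $\eta=\dim\End W$, and every invariant bilinear form on $W$ is alternating. The last condition forces $W\otimes\overline\Q_\ell$ to be a sum of $\eta$ distinct symplectic irreducibles, one of which is $\Pi$. So $\mathcal H^{Fr}$ is a line, while by parity the zero has order at least $2$. Therefore $\mathcal H^{Fr}\subset(Fr-1)\mathcal H$, which is the asserted surjectivity. Finally, the invariant forms on $\Pi\otimes\Q_\ell[\varepsilon]$ are products of the form on $\Pi$ with invariant forms on $\Q_\ell[\varepsilon]$, and the symmetric ones among the latter form a line.
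\end{proof}

\section{Local conditions and boxes}\label{s:boxes}

\subsection{Counting}
Fix $a\in\EE_0$ which is non-zero modulo $d_o$. Let $\Cl$ be the ray class group of modulus $\sum_{v\in S}v$, formed with divisors of all degrees. A \emph{pattern} is a finitely supported function from the places outside $S$ to $\EE\cup\{0\}$, and an $\EE_0$-pattern is one with values in $\EE_0\cup\{0\}$. Each $f\in\FF(n)$ has the pattern $v\mapsto v(f)$, and boundedly many $f$ share a pattern.

Put $b=\#\EE_0$ and let $0<z\le1$. The product $\prod_v(1+(b-1+z)T^{\deg v})$, with any finite set of places omitted, is $(1-qT)^{-(b-1+z)}$ times a function which is holomorphic for $|T|<q^{-1/2}$ and positive at $1/q$. This counts $\EE_0$-patterns. The sum of $q^{-\hgt/w_0}$ over the patterns taking no value in $\EE_0$ converges geometrically. It follows that
\begin{equation}\label{eq:count}
\sum_{f\in\FF(n)}z^{\#\{v\notin S:\,v(f)=a\}}\ll q^{n/w_0}n^{b-2+z}.
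\end{equation}

\begin{lemma}\label{lem:lower}
Let $\EE_0$ generate $d_1\Z/d\Z$, where $d_1\mid d$, and let $f_0\in\bigcup_n\FF(n)$. For large $n$, the number of $f\in\FF(n)$ lying in $f_0F^{\times d_1}$ is $\gg q^{n/w_0}n^{b-1}\gg\#\FF(n)$.
\end{lemma}

\begin{proof}
An $\EE_0$-pattern is $d_1$ times a divisor modulo $d/d_1$, and so has a class in the finite group $\Cl/(d/d_1)$. By the Chebotarev theorem we may choose for each class an $\EE_0$-pattern representing it, disjoint from the pattern of $f_0$. There are $\gg q^{n/w_0}n^{b-1}$ $\EE_0$-patterns of height at most $n-O(1)$ disjoint from all of these and from that of $f_0$. Adding a suitable representative to one of them gives the pattern of some $y^{d_1}$ with $y\equiv1$ at $S$. Then $f_0y^{d_1}\in\FF(n)$.
\end{proof}

Put $N=(\log n)^2$. Call $f\in\FF(n)$ \emph{good} if its pattern has the following properties.
\begin{enumerate}
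\item Its support has at most $N$ places, and those with value outside $\EE_0$ have total degree at most $N$.
\item The places of the support of degree at least $n^{1/4}$ have distinct degrees.
\item At least $\frac14\log n$ of these have value $a$.
\end{enumerate}

\begin{lemma}\label{lem:good}
All but a proportion $O(n^{-1/30})$ of $\FF(n)$ is good.
\end{lemma}

\begin{proof}
By the pattern count and Lemma~\ref{lem:lower}, the probability that $f$ agrees with a given pattern $P$ on the support of $P$ is $O(q^{-\hgt(P)/w_0})$. So the mean of $2^{\#\text{support}}$ is $n^{O(1)}$. If $D$ is the total degree in (1), the mean of $q^{D/2w_0}$ is bounded. This deals with (1). Condition (2) fails with probability $\ll\sum_{D\ge n^{1/4}}D^{-2}$.

By \eqref{eq:count} with $z=3/4$, the probability that the value $a$ is taken at most $\frac34\log n$ times is $\ll n^{\frac34\log\frac43-\frac14}$. If $Y$ counts the places of degree less than $n^{1/4}$ with value $a$, the mean of $2^Y$ is $O(n^{1/4})$. So $Y\ge\frac12\log n$ has probability $\ll n^{\frac14-\frac12\log2}$. This deals with (3).
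\end{proof}

\subsection{Boxes}
Let $f$ be good, and let $\p_i$, $i\in\II$, be the places of degree at least $n^{1/4}$ where its pattern has value $a$. Let $X_i$ be the set of places in the class of $\p_i$ in $\Cl$. Then $\#X_i\gg q^{\deg\p_i}/\deg\p_i$. For $\p\in X_i$ let $z_\p$ be the function with divisor $\p-\p_i$ which is $\equiv1$ at $S$. For $g=(g_i)\in\prod_iX_i$ put
\[
f_g=f\prod_{i\in\II}z_{g_i}^a.
\]
These are distinct good elements, and we call their set a \emph{box}. The boxes partition the good elements, so it suffices to prove Theorem~\ref{thm:main} uniformly on boxes.

We fix a box; probabilities and means now refer to $g$. We also fix a small $\theta>0$. Implied constants do not depend on the box or on $\theta$, and $n$ is large in terms of $\theta$.

\section{Generators, relations, and a pairing}\label{s:relations}

Subgroups are closed, maps are continuous, and $[x,y]=xyx^{-1}y^{-1}$.

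\subsection{The Galois group of a box}
Let $K_0\supset F(\mu)$ be the field cut out by a fixed open normal pro-$\ell$ subgroup of $G_0$. Let $d'$ be the prime-to-$\ell$ part of $d_o$ and put $K=K_0(f_g^{1/d'})$. By the hypothesis of Theorem~\ref{thm:main}, $d'$ divides every element of $\EE_0$. So $K$ is independent of $g$, is Galois of bounded degree over $F$, and has genus $O(N)$.

Put $X=\bigcup X_i$. Let $\Sigma$ consist of $S$ and the places $v\notin X$ with $d_o\nmid v(f)$. Let $G$ be the Galois group over $F$ of the maximal pro-$\ell$ extension of $K$ unramified outside $\Sigma\cup X$. Choosing $d_o$-th roots of $f$ and of the $z_\p$, we get surjections $\tilde\kappa_{f_g}:G\to\GG$.

For $v\in\Sigma\cup X$ choose a decomposition group in $G_F$, a generator $\tau_v$ of an $\ell$-Sylow subgroup of its inertia group, and an arithmetic Frobenius element $\phi_v$ normalizing that subgroup. Then
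\[
r_v:=\phi_v\tau_v\phi_v^{-1}\tau_v^{-q_v}=1,\qquad q_v=q^{\deg v}.
\]
Fix a generator $t$ of the non-trivial $\ell$-group $\mu^a$. We normalize $\tau_\p$, $\p\in X$, so that $\tilde\kappa_{f_g}(\tau_\p)$ is $t$ when $\p$ occurs in $g$. Otherwise it is $1$.

The quotient of $G$ by the normal closure of the $\tau_\p$ has $O(N)$ generators, by the bounds on $\#\Sigma$ and the genus of $K$. Lift them to elements $x_1,x_2,\dots$ of $G$. Since that normal closure is pro-$\ell$, the $x$'s and the $\tau_\p$ generate $G$. Multiplying each $x$ by powers of the $\tau_\p$, $\p\ne\p_i$, we arrange that $\kappa_{z_\p^a}(x)=1$ for all $\p$. Then $\tilde\kappa_{f_g}(x)$ is independent of $g$.

\begin{lemma}\label{lem:cheb}
The decomposition groups can be chosen so that the following holds. Let $i\in\II$, and let $\overline G$ be a quotient of $G$ of order at most $\exp(n^{1/8})$ which is unramified at all places of $X_i$ and at all but two places of each other $X_{i'}$. Let $\varphi:\overline G\to\C$ have modulus $1$, and suppose $\varphi(\delta y)=\zeta\varphi(y)$ for all $y$, with $\delta$ a commutator and $\zeta\ne1$. Then the mean of $\varphi(\phi_\p)$ over $\p\in X_i$ has modulus at most $\exp(-n^{0.24})$.
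\end{lemma}

\begin{proof}
Conjugate the decomposition groups by independent Haar random elements. There are at most $\exp\exp O(n^{1/8})$ triples $(i,\overline G,y)$ with $y\in\overline G$, since there are $q^{O(n)}$ possible sets of ramified places, and the group attached to each has $O(N)$ generators. By Hoeffding's inequality, the proportion of $\p\in X_i$ with $\phi_\p\mapsto y$ is within $(\#X_i)^{-1/3}$ of its expectation, except with probability $2\exp(-2(\#X_i)^{1/3})$. Some choice therefore works for all triples.

It remains to treat the average of $\varphi$ over conjugacy classes. This is orthogonal to the characters of degree $1$, so it is a combination, with coefficients of modulus at most $1$, of irreducible characters $\xi$ of larger degree. Detect $X_i$ among the places of its degree $D$ by finite order characters of $\Cl$. The twist of $\xi$ by such a character has no geometric invariants, and its $L$-function has degree $O(n\dim\xi)$, because all wild ramification comes from $K_0$. By Weil's theorem its sum over the places of degree $D$ is $O(nq^{D/2}\dim\xi)$. As $D\ge n^{1/4}$, this suffices.
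\end{proof}

\subsection{Free groups}
Take the free profinite group on symbols $x_1,x_2,\dots$ and $\tau_\p$, $\p\in X$. Let $\Phi$ be its largest quotient in which the kernel of the map to $\gal(K/F)$ becomes pro-$\ell$, and let $R=\ker(\Phi\to G)$. Lift the remaining elements $\phi_v,\tau_v$ to $\Phi$, so that $r_v\in R$.

Define $\Psi$ in the same way from the symbols $x_1,x_2,\dots$ and $\tau_i$, $i\in\II$. A homomorphism from $\Psi$ lifts through any extension by a pro-$\ell$ group, with arbitrary lifts of the generators. Let $\pi_g:\Phi\to\Psi$ fix the $x$'s, send $\tau_{g_i}$ to $\tau_i$, and kill the other $\tau_\p$. Put $R_g=\pi_g(R)$. Then $\Psi/R_g$ is the quotient of $G$ unramified outside $\Sigma$ and $g$, and the surjection $\Psi\to\GG$ induced by $\tilde\kappa_{f_g}$ \emph{does not depend on $g$}.

For $v\in\Sigma$ put $\phi_v(g)=\pi_g(\phi_v)$ and $\tau_v(g)=\pi_g(\tau_v)$. For $i\in\II$ put $\phi_i(g)=\pi_g(\phi_{g_i})$ and $\tau_i(g)=\tau_i$.

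Let $\er_i:\Psi\to\Psi$ erase $\tau_i$ and fix the other generators, and put $\er_J=\prod_{i\in J}\er_i$. A function $y(g)\in\Psi$ is \emph{regular at $i$} if $\er_iy(g)$ does not depend on $g_i$. For $y\in\Phi$, $\pi_g(y)$ is regular at every index. A function $\pi_g(y_{g_i})$ is regular at every index other than $i$, and also at $i$ if each $y_\p$ lies in the normal closure of $\tau_\p$.

\begin{lemma}\label{lem:normal}
$R$ is normally generated by the $r_\p$, $\p\in X$, and $O(N)$ other elements.
\end{lemma}

\begin{proof}
Let $\widetilde\Phi$ be the quotient of $\Phi$ by the $r_\p$. Let $\widetilde\Phi^0$ and $G^0$ be the kernels of the maps from $\widetilde\Phi$ and $G$ to $\gal(K/F)$. With coefficients in $\F_\ell\cong\mu_\ell$, the number of further relations needed is at most
\[
\dim H^1(\widetilde\Phi^0)-\dim H^1(G^0)+\dim\ker\bigl(H^2(G^0)\to H^2(\widetilde\Phi^0)\bigr).
\]
Let $Y$ be the number of places of $K$ over $X$. Since $\phi_\p$ normalizes $\langle\tau_\p\rangle$ in $\widetilde\Phi$, the first term is at most $Y+O(N)$. By Kummer theory and the unit theorem the second is at least $Y$.

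The local Galois groups at $X$ map to $G$ through $\widetilde\Phi$, so a class in the kernel is locally trivial over $X$. If $U_K$ is the curve of $K$ with the places over $\Sigma\cup X$ removed, then $H^2(G^0)$ injects into $H^2(U_K,\mu_\ell)$, which is an extension of $\operatorname{Br}(U_K)[\ell]$ by $\operatorname{Pic}(U_K)/\ell$. So the third term is $O(N)$.
\end{proof}

\begin{prop}\label{prop:identity}
For each $k\ge1$ there is a product of $O(\ell^kN)$ factors, in a fixed order, which equals $1$ in $\Psi$ for every $g$. Each factor has one of two forms, with $r=r(g)\in R_g$ regular at every index.
\begin{enumerate}
\item[(A)] $yry^{-1}r^{-\alpha}$, where $y\in\Psi$ and the integer $\alpha\equiv\chi(y)\pmod{\ell^k}$ are constant.
\item[(B)] $r^u$, where $r=\sigma\tau\sigma^{-1}\tau^{-\alpha}$, $\alpha=\chi(\sigma)$, and $\tau=\tau_v(g)$ for an index $v\in\Sigma\sqcup\II$, to which the factor \emph{belongs}.
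\end{enumerate}
To each $v$ belongs one factor with $\sigma=\phi_v(g)$ and $\ell\nmid u$. The other factors (B) belong to indices $i\in\II$ and have $\sigma=\pi_g(\sigma_{g_i})$ with $\sigma_\p\in R$. The integers $\alpha$ and $u$ in (B) are constant for $v\in\Sigma$ and depend only on $g_v$ for $v\in\II$, and $|u|\le\ell^k$.
\end{prop}

\begin{proof}
Given an extension of the local Galois group at $v$ by $\mu_{\ell^k}$, evaluate $r_v$ on lifts of $\phi_v$ and $\tau_v$. The result is independent of the lifts, and this defines a homomorphism $H^2(F_v,\mu_{\ell^k})\to\mu_{\ell^k}$. A class in its kernel splits over $\langle\phi_v,\tau_v\rangle$, which has index prime to $\ell$. So it is an isomorphism, and the local invariant is a unit $u_v$ times it.

Apply the reciprocity law for the Brauer group to the extension of $G$ defined by a $\Phi$-equivariant homomorphism $R\to\mu_{\ell^k}$. We find that every such homomorphism kills $\prod_{v\in\Sigma\cup X}r_v^{u_v}$. This product therefore lies in the subgroup generated by the $yry^{-1}r^{-\chi(y)}$ and the $r^{\ell^k}$, for $y\in\Phi$ and $r\in R$.

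Let $\Phi^1$ be the kernel of $\Phi\to\gal(K(\mu_{\ell^k})/F)$. It is pro-$\ell$ and has a transversal $\{\gamma\}$ consisting of $O(\ell^k)$ words in the $x$'s. It is generated by $O(\ell^kN)$ words in the $x$'s and the $\gamma\tau_\p\gamma^{-1}$. Modulo $[R,\Phi^1]$ the group $R$ is abelian, and our product is a product of factors (A), one for each $\gamma$ and one $\ell^k$-th power.

Now if a nilpotent group $H$ is generated by $y_1,\dots,y_s$ and $H_1$ is normal, every element of $[H_1,H]$ is $[y_1,h_1]\cdots[y_s,h_s]$ with $h_i\in H_1$ \cite[1.2.5]{Seg}. By compactness the same holds for pro-$\ell$ groups. Apply it to $[R,\Phi^1]$. A commutator $[\gamma\tau_\p\gamma^{-1},r']$ equals $(\gamma r^{-1}\gamma^{-1}r^{\alpha})r^{-\alpha}$ with $r=[\gamma^{-1}r'\gamma,\tau_\p]$, which is a factor (A) times a factor (B). Order the factors in the same way for all $\p\in X_i$ and apply $\pi_g$. The factors attached to places not in $g$ disappear.
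\end{proof}

\subsection{Heisenberg cochains}\label{ss:heis}
Let $c_1,c_2$ be cocycles of a group and $\beta$ an equivariant pairing of their modules into a module $A$. A \emph{Heisenberg cochain} is an $A$-valued function with
\[
H(xy)=H(x)+xH(y)+\beta(c_1(x),xc_2(y)).
\]
On $\Psi$, with pro-$\ell$ coefficients, there is a unique one vanishing on the generators, by the lifting property. If $\delta$ acts trivially on all three modules, then
\begin{equation}\label{eq:conj}
H(y\delta y^{-1})=yH(\delta)+\beta(c_1(y),yc_2(\delta))-\beta(yc_1(\delta),c_2(y)).
\end{equation}
Suppose $A$ is killed by $\ell^k$ and the group acts on it by $\chi$. Suppose an identity of the shape in Proposition~\ref{prop:identity} holds, and that its elements $r$ act trivially and have $c_1(r)=0$. Since $H$ is additive on such elements, \eqref{eq:conj} gives
\begin{equation}\label{eq:eval}
\sum_{\rm(A)}\beta(c_1(y),yc_2(r))+\sum_{\rm(B)}uH(r)=0.
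\end{equation}
Write $\partial z$ for the coboundary $y\mapsto(y-1)z$. If $c_1=\partial z$ on $\langle\sigma,\tau\rangle$, then $H+\beta(z,c_2)$ is a cocycle there. An $A$-valued cocycle kills $r=\sigma\tau\sigma^{-1}\tau^{-\chi(\sigma)}$ when $\chi(\tau)=1$, so
\begin{equation}\label{eq:local}
H(r)=-\beta(z,c_2(r)).
\end{equation}

\subsection{The pairing}
Let $M$ be a fixed $\GG$-stable lattice in $W$, $W'$ or $\widetilde W$, and put $M'=\Hom(M,\Z_\ell(1))$. Put $\lambda=t-1$. Since $t$ acts by primitive roots of unity of $\ell$-power order, there is an $e\ge1$ such that $\lambda^e$ is $\ell$ times a unit of $\Z_\ell[t]$.

Let $Z$ be the group of cocycles $\Psi\to M$, which is free of rank $O(N)$, and put
\[
Z_m(g)=\{c\in Z: c(R_g)\subset\ell^mM\}.
\]
Define $Z'$ and $Z'_m(g)$ likewise from $M'$. Let $Y_m(g)$ be the compact group of tuples $\xi=(c',(z'_v)_{v\in\Sigma\sqcup\II})$, with $c'\in Z'_m(g)$ and $z'_v\in M'$, such that $c'\equiv\partial z'_v\pmod{\ell^m}$ at $\phi_v(g)$ and $\tau_v(g)$, and $c'(\tau_i)=\lambda z'_i$ for $i\in\II$. For $k=m+h$ and $c\in Z$ put
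\[
\Theta_g(c,\xi)=\sum_{\rm(A)}\langle c'(y),yc(r)\rangle-\sum_{\rm(B)}u\langle z'_v,c(r)\rangle\in\Z/\ell^k\Z.
\]
We will use repeatedly that if $c(\tau_i)=\lambda z$ and $\alpha=\chi(\sigma)$, then
\begin{equation}\label{eq:tame}
c(\sigma\tau_i\sigma^{-1}\tau_i^{-\alpha})=(1-t^\alpha)\bigl(c(\sigma)-(\sigma-1)z\bigr).
\end{equation}

\begin{lemma}\label{lem:theta}
\leavevmode
\begin{enumerate}
\item $\Theta_g$ is bilinear, and vanishes for $c\in Z_k(g)+\ell^hZ$.
\item It is unchanged if $\xi$ is replaced by $(c'-\partial z',(z'_v-z'))$.
\item The image of $Y_m(g)$ in $Z'$ contains $\ell^{C_0}Z'_m(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:eval} and \eqref{eq:local} modulo $\ell^m$, all values of $\Theta_g$ are divisible by $\ell^m$. This gives (1). The same formulas modulo $\ell^k$, for the cocycle $\partial z'$, give (2).

For (3), the indices in $\II$ are handled by \eqref{eq:tame}. For $v\in\Sigma$ we need a bounded power of $\ell$ to kill $H^1(F_v,M'/\ell^m)$. If $v\notin S$, inertia acts through a non-trivial subgroup of $\mu$, so $\ell$ kills its cohomology and $\ell^2$ will do. If $v\in S$, the local module is determined by the prescribed local class of $f$. Its cohomology groups are finite by Lemma~\ref{lem:coh}(1), local duality and the Euler characteristic formula.
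\end{proof}

\section{Brunnian words}\label{s:brunnian}

\subsection{Statement}\label{ss:setting}
Let $k\le\theta\log n$ and $A=\Z/\ell^k\Z$. Call a function on $\Psi$ \emph{small} if it factors through a quotient of order $\exp(n^{O(\theta)})$.

Let $D_i:\Psi\to\Z_\ell[[\Psi]]$ be the Fox derivative: $D_i(xy)=D_ix+xD_iy$, $D_i\tau_i=1$, and $D_i$ kills the other generators. We extend $A$-valued functions linearly to $\Z_\ell[[\Psi]]$. If a function is small and its left translates span a module $\mathcal M$ of order $\exp(n^{O(\theta)})$, then its composite with $D_i$ is small, being a coordinate of a cocycle with values in $\Hom(\mathcal M,A)$.

Let $I=\{1,\dots,j\}\subset\II$, and for $J\subset I$ put $\Brun_J=\bigcap_{i\in J}\ker\er_i$. Suppose given the following.
\begin{itemize}
\item A lattice $V$ of bounded rank with an action of $\Psi$, in which all $\tau_i$, $i\in I$, act by one operator $t$, satisfying the same cyclotomic equation as on $M$, with $yty^{-1}=t^{\chi(y)}$.
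\item A bilinear form $b:V\times V\to A$ with $b(yv,yv')=\chi(y)b(v,v')$. We put $Q(v)=b(v,v)$ and $B=b+b^{\mathsf T}$, where $\mathsf T$ denotes transposition.
\item A cocycle $C:\Psi\to V$ with $C(\tau_i)=\lambda v_i$ for $i\in I$, where $v_i\in\lambda V$ and $v_1=0$.
\end{itemize}
We assume
\[
B(\lambda^{j+1}V,V)=0,\qquad 5\le j\le ek<2(j-2).
\]
The adjoint of $\lambda$ is $-t^{-1}\lambda$, and $Q(\lambda v)=-B(\lambda v,v)$. Define
\[
\Lambda_0(y)=\chi(y)Q\bigl(\lambda C(\er_1\er_2y)\bigr),\qquad \Lambda(y)=\Lambda_0(D_2y).
\]
The translates of $\Lambda_0$ are $\chi$ times polynomials of degree at most $2$ in $C(\er_1\er_2y)$, so $\Lambda$ is small. It factors through $\er_1$, and $\Lambda(\delta y)=\Lambda(\delta)+\Lambda(y)$ for $\delta\in\ker\er_2$.

\begin{prop}\label{prop:brun}
There is a small function $\hh:\Psi\to A$, additive on $\Brun_I$, such that for all $y\in\Psi$:
\begin{enumerate}
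\item $\hh(y\delta y^{-1})=\chi(y)\hh(\delta)+b(C(y),yC(\delta))$ for $\delta\in\Brun_I$;
\item for $\delta\in\Brun_{I\setminus i}$, $\hh([\delta,\tau_i])$ is $-b(v_i,C([\delta,\tau_i]))$ if $i\ne1$, and is $-\Lambda(\delta)$ if $i=1$.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[(3)] $\Lambda(y\delta)-\Lambda(y)=\Lambda(\delta)+B(C(y),\lambda yC(\delta))$ for $\delta\in\Brun_{I\setminus1}$.
\end{enumerate}
\end{prop}

\subsection{Cube modules}\label{ss:cube}
Let $P$ be a $\Psi$-module on which the $\tau_i$, $i\in I$, act by an operator $t$ of $\ell$-power order with $yty^{-1}=t^{\chi(y)}$. The action factors through $\langle t\rangle^I\rtimes\er_I\Psi$, and the $i$-th coordinate there factors through $\er_{i'}$ for every $i'\ne i$. So $\Brun_J$ acts trivially if $\#J\ge2$.

Fix $J\subset I$. For $J'\subset J$ let $1_{J'}$ be the function on subsets $\omega\subset J$ which is $1$ if $J'\subset\omega$ and $0$ otherwise. The \emph{cube module} $\mathbf P$ consists of the functions
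\[
\sum_{J'\subset J}1_{J'}\lambda^{\#J'}v_{J'},\qquad v_{J'}\in P.
\]
Let $\Psi$ act at the vertex $\omega$ through $\er_{J\setminus\omega}$. Then $\tau_i$, $i\in J$, acts as $1+1_i\lambda$, so $\mathbf P$ is stable. A cocycle $C$ with all $C(\tau_i)\in\lambda P$ gives a cocycle $\mathbf C=(C\circ\er_{J\setminus\omega})_\omega$ with values in $\mathbf P$, as one checks on generators. For $\delta\in\Brun_J$ we have $\mathbf C(\delta)=1_JC(\delta)$. Hence
\begin{equation}\label{eq:depth}
C(\Brun_J)\subset\lambda^{\#J}P.
\end{equation}

\subsection{Splitting the form}
The form $b$ need not vanish on $\lambda^{j+1}V$. The next lemma separates off the part which does not.

\begin{lemma}\label{lem:split}
Suppose $\ell$ is odd or $j$ is even. There is a module $P$ as in \ref{ss:cube}, free over $A$ of rank $n^{O(\theta)}$, an equivariant surjection $P\to V/\ell^kV$, and $\chi$-equivariant forms $b_1,s$ on $P$ with
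\[
b=b_1+s-s^{\mathsf T},\qquad b_1(P,\lambda^{j+1}P)=0,\qquad s(P,\lambda^{ek+1}P)=0.
\]
\end{lemma}

\begin{proof}
For odd $\ell$ take $P=V/\ell^kV$, $b_1=B/2$ and $s=b/2$.

Let $\ell=2$ and $k_1=k+ek+1$. Let $U$ be the image of $\er_I\Psi$ acting on $(V\oplus\Z_2(1))/2^{k_1+1}$, and $U_1$ its image modulo $4$. There is an extension $U_2$ of $U_1$ by a $2$-group of bounded order in which no involution of $U_1$ lifts to an involution. Indeed, write $U_1=H/H_1$ with $H$ free of bounded rank and take $H/[H_1,H_1]H_1^2$. If $x$ maps to an involution, the quadratic character of the free group $\langle x,H_1\rangle$ with kernel $H_1$ lifts to $\Z/4\Z$, so $x^2\ne1$ in $U_2$.

Put $\Gamma_0=U\times_{U_1}U_2$. An element of $\Gamma_0$ with square $1$ is trivial modulo $4$, hence modulo $2^{k_1}$. Let $\Gamma=\langle t\rangle\rtimes\Gamma_0$, with $t$ now of order $2^{k_1}$. Lift the action of $\Psi$ to a map $\Psi\to\Gamma$ with $\tau_i\mapsto t$ for $i\in I$. Let $P$ be the free $A[\Gamma]$-module on a basis $(\epsilon_x)$ of $V$.

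An equivariant form on $P$ amounts to its values on the pairs $(\epsilon_x,\gamma\epsilon_{x'})$, $\gamma\in\Gamma$. Group these pairs into blocks $(x,x',\langle t\rangle\gamma)$, $\gamma\in\Gamma_0$. The vanishing conditions can be checked block by block, and transposition sends a block to $(x',x,\langle t\rangle\gamma^{-1})$. Given two distinct blocks interchanged by transposition, put $(b_1,s)=(B,-b^{\mathsf T})$ on one and $(0,0)$ on the other.

On a fixed block $\gamma^2=1$, so $\gamma$ acts trivially on $V/2^k$, $A$ and $\langle t\rangle$. There $b$ is the functional $\varphi(y)=b(\epsilon_x,y\epsilon_x)$ on $\Z[t^{\pm1}]$, and transposition is $t\mapsto t^{-1}$. Put $\upsilon=t+t^{-1}-2=t^{-1}\lambda^2$. The $\upsilon^i$ and $\lambda\upsilon^i$ form a basis of $\Z[t^{\pm1}]$ adapted to the powers of $\lambda$. Define
\[
b_1(\upsilon^i)=\varphi(\upsilon^i),\quad s(\upsilon^{i+1})=-\varphi(\lambda\upsilon^i),\quad b_1(\lambda\upsilon^i)=s(\lambda\upsilon^i)=s(1)=0.
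\]
As $t-t^{-1}=2\lambda-\upsilon$, we have $\varphi=b_1+s-s^{\mathsf T}$. Since $\varphi$ kills the ideal $(\lambda^{ek})$, $s$ kills $(\lambda^{ek+1})$. If $2i\ge j+1$, then $2i-1\ge j+1$ because $j$ is even, and so
\[
\varphi(\upsilon^i)=\pm Q(\lambda^i\epsilon_x)=\mp B(\lambda^i\epsilon_x,\lambda^{i-1}\epsilon_x)=0.
\]
Thus $b_1$ kills $(\lambda^{j+1})$. Both functionals descend to the block, since $t^{2^{k_1}}-1\in(2^k,\lambda^{ek+1})$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:brun}}
First suppose $\ell$ is odd or $j$ is even. Here we use only $3\le j\le ek<2(j-1)$. Take $P$ from the lemma. Lift the $v_i$ to $\lambda P$, with $v_1=0$, and lift $C$ to $P$ with $C(\tau_i)=\lambda v_i$. On $P$ we have $b_1(v,v)=Q(v)$ and $b_1+b_1^{\mathsf T}=B$. We construct $\hh$ as a sum $\hh_s+\hh_1$.

\subsubsection{}
Let $\hh_s$ be the Heisenberg cochain of $(C,C,s)$. By \eqref{eq:depth} it is additive on each $\Brun_{I\setminus i}$. By \eqref{eq:conj} it satisfies (1) with $s-s^{\mathsf T}$ in place of $b$. For $\delta\in\Brun_{I\setminus i}$ we have $b_1(\lambda v_i,tC(\delta))=0$ and $C([\tau_i,\delta])=\lambda C(\delta)$, so
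\begin{equation}\label{eq:tau}
\hh_s([\tau_i,\delta])=b(\lambda v_i,tC(\delta))=-b(v_i,C([\tau_i,\delta])).
\end{equation}

\subsubsection{}
Form $\mathbf P$ and $\mathbf C$ for $J=I\setminus1$, and put
\[
\mathbf b(v,v')=\sum_{\omega\subset J}(-1)^{\#(J\setminus\omega)}b_1(v(\omega),v'(\omega)),\qquad \beta(v,v')=\mathbf b(v,\lambda v').
\]
The alternating sum extracts the coefficient of $1_J$, so $\mathbf b(\mathbf P,\lambda^2\mathbf P)=0$. Hence $\beta$ is a form on $\mathbf P/\lambda\mathbf P$. Since $y\lambda\equiv\chi(y)\lambda y\pmod{\lambda^2}$, it is invariant for the \emph{trivial} action on $A$. Let $H$ be the Heisenberg cochain of $(\mathbf C,\mathbf C,\beta)$. It factors through $\er_1$. Put $\hh_1=-(\chi H)\circ D_1$. This function is small, as $2^j=n^{O(\theta)}$, and it is additive on $\ker\er_1$.

For $\delta\in\ker\er_1$ we have
\[
\mathbf C(\delta)\equiv-\lambda\,(\chi\mathbf C)(D_1\delta)\pmod{\lambda^2\mathbf P},
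\]
since both sides are additive and they agree on conjugates of $\tau_1$. If $\delta$ is also killed by a second $\er_i$, then $\chi(D_1\delta)=0$. For such $\delta$, the defining relation of $H$ and the congruence $D_1(y\delta y^{-1})\equiv yD_1\delta$ modulo $\ker\er_1$ give
\[
\hh_1(y\delta y^{-1})=\chi(y)\hh_1(\delta)+\mathbf b(\mathbf C(y),y\mathbf C(\delta)).
\]
For $\delta\in\Brun_I$ the last term is $b_1(C(y),yC(\delta))$, which proves (1). For $i\neq1$, $\delta\in\Brun_{I\setminus i}$ and $y=\tau_i$, both arguments of $\mathbf b$ lie in $\lambda\mathbf P$. So $\hh_1([\delta,\tau_i])=0$, and \eqref{eq:tau} proves (2) for $i\ne1$. For $i=1$ we get $\hh([\delta,\tau_1])=-H(\delta)$, because $D_1[\delta,\tau_1]\equiv\delta-1$.

\subsubsection{}
We compute $H$ on $\ker\er_2$. Put $\lambda_2=1_2\lambda$. Then $\mathbf C(\ker\er_2)\subset\lambda_2\mathbf P$, and $\beta$ vanishes on $\lambda_2\mathbf P\times\lambda_2\mathbf P$. So $H$ is additive on $\ker\er_2$.

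Let $y=\gamma\tau_2\gamma^{-1}$. To compute $H(y)$ we may assume $\gamma=\er_1\er_2\gamma$. Modulo $\lambda\mathbf P$ we have $\mathbf C(\tau_2)\equiv0$ and $\mathbf C(y)\equiv-\chi(\gamma)\lambda_2\mathbf C(\gamma)$. Expanding $H(y\gamma)=H(\gamma\tau_2)=H(\gamma)$ gives
\[
H(y)=\chi(\gamma)\beta(\lambda_2\mathbf C(\gamma),\mathbf C(\gamma))=\sum_{J'\subset\{3,\dots,j\}}(-1)^{\#J'}\Lambda(\er_{J'}y).
\]
By additivity the outer terms agree on all of $\ker\er_2$. Thus $H=\Lambda$ on $\Brun_{I\setminus1}$, which completes (2).

For (3), put $v=yC(\delta)\in\lambda^{j-1}P$. By \eqref{eq:conj},
\[
\Lambda(y\delta)-\Lambda(y)=H(y\delta y^{-1})=\Lambda(\delta)+b_1(C(y),\lambda v)-b_1(v,\lambda C(y)),
\]
and $-b_1(v,\lambda C(y))=b_1(\lambda v,C(y))$.

\subsubsection{}
Finally let $\ell=2$ and let $j$ be odd. Apply the case just proved to $I\setminus3$ and the cube module
\[
V^*=\{(v,v')\in V\oplus V: v-v'\in\lambda V\},\qquad C^*=(C,C\circ\er_3),\qquad b^*=b\oplus(-b).
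\]
Here $B^*(\lambda^jV^*,V^*)=0$, $v_i^*=(v_i,v_i)$ and $\Lambda^*=\Lambda-\Lambda\circ\er_3$. For $\delta\in\ker\er_3$ the resulting formulas are the ones asserted. The remaining case of (2), $i=3$, follows from (1) for $V^*$ with $y=\tau_3$, as in \eqref{eq:tau}. \qed

\section{Equidistribution}\label{s:equi}

\subsection{Statement}
Let $6<h\le m$ and $k=m+h\le\theta\log n$. Let $\Psi_m$ be the smallest quotient of $\Psi$ through which the action on $(M\oplus M')/\ell^m$ and all cocycles with values there factor. It has order $\ell^{O(mN)}$.

Let $\dd(g)$ be the list of the images in $\Psi_m$ of the $\phi_v(g)$, the $\tau_v(g)$, and the $O(N)$ normal generators of $R_g$ supplied by Lemma~\ref{lem:normal}. It takes at most $\exp O(mN^2)$ values. It determines $Y_m(g)$, and also $Z_{m'}(g)$ and $Z'_{m'}(g)$ for $m'\le m$.

On $M\oplus M'$ put $b((z,z'),(y,y'))=\langle z',y\rangle$ and $B=b+b^{\mathsf T}$. Given $c\in\ell Z$ and $\xi\in Y_m(g)$, put
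\[
C=(c,c'),\qquad v_i=(\lambda^{-1}c(\tau_i),z'_i)\quad(i\in\II).
\]
Let $V_i$ be the $\Z_\ell$-span of the values of $C-\partial v_i$; it is a $\Psi$-submodule. Fix $i_0\in\II$, and call $(c,\xi)$ \emph{degenerate} if $B(V_{i_0},V_{i_0})\subset\ell^{h-6}\Z_\ell$. Put $\psi(x)=\exp(2\pi\sqrt{-1}\,x/\ell^k)$.

\begin{prop}\label{prop:equi}
Let $\theta$ be small enough. Fix a value $\dd$, and let $Z_m$ and $Y_m$ be the groups it determines. If $(c,\xi)\in\ell Z_m\times Y_m$ is not degenerate, then the mean of $1_{\dd(g)=\dd}\,\psi(\Theta_g(c,\xi))$ has modulus at most $\exp(-n^{1/5})$.
\end{prop}

The proof occupies the rest of this section.

\subsection{Choice of the variables}
We have $\lambda(v_{i'}-v_i)=(C-\partial v_i)(\tau_{i'})\in V_i$, and hence $\lambda V_{i'}\subset V_i$, for all $i,i'$. The elements $v_i-v_{i_0}$ fall into boundedly many classes of $\lambda^{-1}V_{i_0}/\lambda^2V_{i_0}$, so one class contains $\gg\log n$ indices. Call one of these $1$, and put $V=V_1$.

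Let $j$ be the largest integer with $B(\lambda^jV,V)\not\subset\ell^k\Z_\ell$. Since $V\supset\ell V_{i_0}$, non-degeneracy gives
\[
e(m+4)\le j<ek.
\]
For small $\theta$ we can therefore choose indices $I=\{1,\dots,j\}$ in this class. By Lemma~\ref{lem:theta} we may subtract $\partial v_1$ from $C$ and $v_1$ from the $v_i$. Reducing $b$ modulo $\ell^k$, we are then in the situation of \ref{ss:setting}. We fix the coordinates of $g$ outside $I$.

Put $V^\flat=\{v\in V:B(\lambda^jv,V)=0\text{ in }A\}$. This submodule contains $\lambda V$ and $V\cap\ell^m(M\oplus M')$. If $\dd(g)=\dd$, then by \eqref{eq:tame} and the definition of $Y_m$,
\begin{equation}\label{eq:flat}
C(R_g)\subset V^\flat,\qquad C(\phi_i(g))\in V^\flat\quad(i\in I).
\end{equation}

\subsection{Cells}
Choose a quotient $\overline\Psi$ of $\Psi$ through which the following all factor: $\Psi\to\Psi_k$, $\chi\bmod\ell^k$, $\hh$, $\Lambda$, the action on $V/\ell^kV$, and $C\bmod\ell^kV$. Intersecting the kernel with its preimages under the $2^j$ maps $\er_J$, we arrange that these maps descend to $\overline\Psi$. We can do all this with $\#\overline\Psi\le\exp(n^{O(\theta)})$.

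An element of $\overline\Psi$ killed by all $\er_i$, $i\in J$, lifts to $\Brun_J$: take any lift $y$, and replace $y$ by $y\,\er_i(y)^{-1}$ for each $i\in J$ in turn.

Consider the functions $r,\sigma,\tau$ of Proposition~\ref{prop:identity} and the normal generators of $R_g$. For $i\in I$ let $\TT_i(g)$ record the image of $\er_iy(g)$ in $\overline\Psi$ for each such function $y$ which is regular at $i$ by construction, that is, for all but the $\sigma$ belonging to $i$. Let it also record $u$ and $\alpha\bmod\ell^k\#\overline\Psi$ for the factors (B) not belonging to $i$. Then $\TT_i$ does not depend on $g_i$. A \emph{cell} is a fiber of $(\TT_i)_{i\in I}$. There are $\exp(n^{O(\theta)})$ cells.

At two points of a cell, the values in $\overline\Psi$ of a function $\sigma$ belonging to $i\in I$ differ by an element of $\Brun_{I\setminus i}$. Those of the other functions differ by elements of $\Brun_I$. By \eqref{eq:depth}, applied to $\lambda^{-1}(M\oplus M')$, all these elements die in $\Psi_m$. So $\dd(g)$ is constant on cells. We fix a cell on which it equals $\dd$.

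\begin{lemma}\label{lem:variation}
On the cell, $\Theta_g(c,\xi)$ differs by a constant from $\sum u\alpha\Lambda(\sigma(g))$, the sum being over the factors (B) belonging to the index $1$.
\end{lemma}

\begin{proof}
Consider the group of pairs $(y,y')\in\overline\Psi\times\overline\Psi$ with $y'y^{-1}$ in the image of $\Brun_I$. It carries the cocycles $c'(y)\in M'/\ell^h$ and $\dot c=c(y')-c(y)\in\ell^mM/\ell^kM$. By Proposition~\ref{prop:brun}(1), $H=\hh(y'y^{-1})$ is a Heisenberg cochain for them.

Let $g,g'$ lie in the cell. The pairs $r=(r(g),r(g'))$ satisfy the identity of Proposition~\ref{prop:identity} in this group. By \eqref{eq:eval},
\[
\Theta_{g'}-\Theta_g=-\sum_{\rm(B)}u\bigl(H(r)+\langle z'_v,\dot c(r)\rangle\bigr).
\]
If $v\notin I$, the pairs $\sigma$ and $\tau$ also lie in the group, and the term vanishes by \eqref{eq:local}.

If $v=i\in I$, write $\sigma=\sigma(g)$ and $\sigma(g')=\sigma\delta$ with $\delta\in\Brun_{I\setminus i}$. Then $r(g')r(g)^{-1}=\sigma[\delta,\tau_i]\sigma^{-1}$. Parts (1) and (2) of Proposition~\ref{prop:brun} give
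\[
H(r)=-\langle\sigma z'_i,\dot c(r)\rangle+\langle c'(\sigma),\dot c(r)\rangle-1_{i=1}\,\alpha\Lambda(\delta).
\]
Here $c'(\sigma)\equiv(\sigma-1)z'_i\pmod{\ell^h}$. For $i=1$, part (3) and \eqref{eq:flat} give $\Lambda(\delta)=\Lambda(\sigma(g'))-\Lambda(\sigma(g))$. The lemma follows.
\end{proof}

\subsection{Cubes}
Choose distinct places $\p_i^0,\p_i^1\in X_i$ for $2\le i\le j$. Suppose that at all $2^{j-1}$ vertices $g$ of this cube, $\TT_1$ has the same value as on our cell. Define
\[
\Omega:\Phi\to A,\qquad \Omega(y)=\sum_{g}\pm\Lambda(\er_1\pi_gy),
\]
the alternating sum over the vertices. The coordinate $g_1$ plays no role here.

\begin{lemma}\label{lem:omega}
$\Omega$ factors through $G$. There are a commutator $\delta$ and a non-zero $x\in A$ with $\Omega(\delta y)=x+\Omega(y)$ for all $y$.
\end{lemma}

\begin{proof}
Put $J=\{3,\dots,j\}$. For $\omega\subset J$ let $\varpi_\omega=\er_1\er_2\pi_g$, where $g_i=\p_i^1$ for $i\in\omega$ and $g_i=\p_i^0$ for $i\in J\setminus\omega$. Let $\Phi$ act on the cube module $\mathbf V$ for $J$ through the $\varpi_\omega$, and put $\mathbf C=(C\circ\varpi_\omega)_\omega$. As in \ref{ss:cube}, this is a cocycle with values in $\mathbf V$. Let $D$ be the difference of the Fox derivatives on $\Phi$ with respect to $\tau_{\p_2^0}$ and $\tau_{\p_2^1}$. Up to sign,
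\[
\Omega=\Omega_0\circ D,\qquad \Omega_0(y)=\chi(y)\sum_\omega(-1)^{\#\omega}Q(\lambda\mathbf C(y)(\omega)).
\]

Let $\mathbf V^\flat$ be the cube module of $V^\flat$. It contains $\lambda\mathbf V$ and all functions with values in $\ell^kV$. For $v=\sum1_{J'}\lambda^{\#J'}v_{J'}$, the alternating sum of $Q(\lambda v)$ is, up to sign,
\[
Q(\lambda^{j-1}v_J)+\sum B(\lambda^{\#J'+1}v_{J'},\lambda^{\#J''+1}v_{J''}),
\]
summed over unordered pairs of distinct sets with $J'\cup J''=J$. The first term is $0$, as $2j-3>j$. The others depend only on the coefficients modulo $V^\flat$. So $\Omega_0(y)$ depends only on $\chi(y)$ and $\mathbf C(y)\bmod\mathbf V^\flat$.

\emph{$\Omega_0$ factors through $G$.} We show that each normal generator $r$ of $R$ acts trivially on $\mathbf V/\mathbf V^\flat$ and has $\mathbf C(r)\in\mathbf V^\flat$. Let $g^*$ be a point of the cell. Applying $\er_1\er_2$ to an element changes its action on $V$ by a power of $t$, and its value under $C$ by an element of $\lambda V$.

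Suppose $r$ is not one of the $r_\p$ with $\p\in\{\p_i^0,\p_i^1\}$, $i\in J$. By the hypothesis on $\TT_1$, the image of $\varpi_\omega r$ in $\overline\Psi$ is independent of $\omega$ and comes from $\er_1\er_2R_{g^*}$. So \eqref{eq:flat} gives the claim. Now let $\p\in\{\p_i^0,\p_i^1\}$ with $i\ge2$. At the vertices containing $\p$, the image of $\varpi_\omega\phi_\p$ is that of $\er_1\er_2\phi_i(g^*)$, whose value under $C$ lies in $V^\flat$. For $i\in J$, \eqref{eq:tame} then shows that modulo $\ell^kV$ the function $\mathbf C(r_\p)$ is $1_i$ or $1-1_i$ times an element of $\lambda V^\flat$. Also $r_\p$ acts trivially. This proves the claim. For $i=2$ we have shown that $\mathbf C(\phi_\p)\in\mathbf V^\flat$.

\emph{$\Omega$ factors through $G$.} The map $D:R\to\Z_\ell[[G]]$ is an equivariant homomorphism. So it suffices to show that $\Omega_0(yDr)=0$ for all $y$ and each normal generator $r$. Suppose $r=r_\p$ with $\p\in\{\p_2^0,\p_2^1\}$. Once $\tau_\p$ is erased, $Dr=\pm(\phi_\p-q_\p)$. Moreover $\Omega_0(y\phi_\p)=q_\p\Omega_0(y)$, because $\mathbf C(\phi_\p)\in\mathbf V^\flat$. For any other $r$, $\Omega_0(yDr)$ is the alternating sum of
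\[
\Lambda(\varpi_\omega(y)\,\er_1\pi_g(r))-\Lambda(\varpi_\omega(y)).
\]
The terms with $g_2=\p_2^0$ cancel those with $g_2=\p_2^1$, by the hypothesis on $\TT_1$.

\emph{$\Omega_0$ is not zero.} The values of $C$ span $V$, so there are $\gamma,\gamma'\in\er_I\Psi$ with $B(\lambda^jC(\gamma'),C(\gamma))\ne0$. View them in $\Phi$, using the fixed coordinates of $g$, and put
\[
y_0=[\tau_{\p_j^1},[\dots,[\tau_{\p_3^1},\gamma']\dots]].
\]
This is killed by $\varpi_\omega$ for $\omega\ne J$. At $\omega=J$ it acts trivially, and its value under $C$ is $\chi(\gamma')\lambda^{j-2}C(\gamma')$ modulo $\lambda^{j-1}V$. Hence
\[
\Omega_0(y_0\gamma)=\pm\chi(\gamma\gamma')B(\lambda^jC(\gamma'),C(\gamma))\ne0.
\]
Now $\delta=[y_0\gamma,\tau_{\p_2^0}]$ has the required property, with $x=\pm\Omega_0(y_0\gamma)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:equi}}
Give $u$ and $\alpha$ in Lemma~\ref{lem:variation} their values on the cell. We must bound the mean of $\psi(\sum u\alpha\Lambda(\sigma(g)))$ times the characteristic function of the cell. The latter is a product of $j$ factors, of which the $i$-th does not depend on $g_i$. Apply the Cauchy--Schwarz inequality once for each $i=2,\dots,j$, doubling $g_i$ and discarding the $i$-th factor.

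This bounds the $2^{j-1}$-th power of the modulus of the mean by an average over cubes. Cubes on which $\TT_1$ does not always have the right value contribute $0$. Those with a repeated place contribute at most $j/\min\#X_i$ in all. Since $\Omega$ vanishes on $R$, each remaining cube contributes
\[
\Bigl|\frac1{\#X_1}\sum_{\p\in X_1}\psi\bigl(u\alpha\,\Omega(\phi_\p)\bigr)\Bigr|,
\]
where $u\alpha$ is a unit. The function $\Omega$ factors through $G$ and through a product of $2^{j-1}$ copies of $\overline\Psi$. So for small $\theta$, Lemmas~\ref{lem:cheb} and~\ref{lem:omega} bound this by $\exp(-n^{0.24})$.

Each cell therefore contributes at most $\exp(-n^{0.24-O(\theta)})$. Summing over the cells, and averaging over the coordinates outside $I$, proves the proposition. \qed

\section{End of the proof of the main theorem}\label{s:end}

\subsection{Ranks}
Let $\LL$ be the quotient of $Z$ by the saturation of the coboundaries, and define $\LL'$ likewise. Evaluation at the normal generators of $R_g$ is a linear map from $\LL$ to a power of $M$. Let $s_m=s_m(g)$ be the number of its elementary divisors which are divisible by $\ell^m$, counting one zero for each dimension of the kernel. Define $s'_m$ likewise. These numbers decrease with $m$ to the dimensions of $H^1$ of $M\otimes\Q_\ell$ and $M'\otimes\Q_\ell$, twisted by $f_g$. For $m\ge h$, the image of $Z_m(g)$ in $\LL/\ell^h$ has order between $\ell^{hs_m}$ and $\ell^{hs_{m-h}}$.

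If $M$ lies in $W$ or $W'$, put $M_0=M$. We use $\widetilde W$ only in the situation of Lemma~\ref{lem:coh}(3), and then take $M=M_0[\varepsilon]$ with $M_0$ a lattice in $W$. In all cases the invariant alternating forms on $M$ have rank $\eta$. Call $c\in Z$ \emph{$\Delta$-large} if its image in the group $\LL$ attached to $M_0$ is not divisible by $\ell^{\Delta+1}$.

\begin{lemma}\label{lem:degenerate}
Let $c\in Z_m(g)$ be $\Delta$-large. The $\xi\in Y_m(g)$ for which $(\ell c,\xi)$ is degenerate have Haar measure at most $\ell^{h\eta-(h-C_0(\Delta+1))s'_m}$.
\end{lemma}

\begin{proof}
Write $(\ell c,c')-\partial v_{i_0}=(c^\natural,c'^\natural)$; here $c^\natural$ does not depend on $\xi$. Some value $z$ of $c^\natural$ has image in $M_0$ not divisible by $\ell^{\Delta+2}$.

We claim that $z$ generates a submodule containing $\ell^{\Delta'}M$, with $\Delta'=O(\Delta+1)$. If $M=M_0$, this follows from simplicity and compactness. Otherwise, let $\mathfrak a$ be the annihilator of $M_0$ in the image of $\Z_\ell[\GG]$ in $\End_{\Z_\ell}M$. It is non-zero because $\widetilde W$ is not semisimple, so the submodule of $\widetilde W$ which it kills is exactly $\varepsilon W$. By compactness $\mathfrak az\supset\ell^{\Delta+O(1)}\varepsilon M_0$, and the claim follows from the first case.

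Let $(\ell c,\xi)$ be degenerate and put $V=V_{i_0}$. Its projection to $M$ contains $\ell^{\Delta'}M$. So $(0,z')\in V$ implies $z'\in\ell^{h-6-\Delta'}M'$. Hence the rule $(\ell^{\Delta'}y,\varphi(y))\in V$ defines an equivariant map $\varphi:M\to M'/\ell^{h-6-\Delta'}$, and by degeneracy it is skew-symmetric. Equivariance and skew-symmetry form a fixed finite system of linear equations. So $\varphi$ agrees modulo $\ell^{h_1}$, where $h_1=h-O(\Delta+1)$, with an exact solution, and these form a lattice of rank $\eta$.

As $\ell^{\Delta'}c'^\natural\equiv\varphi\circ c^\natural$, the class of $\ell^{\Delta'}c'$ in $\LL'/\ell^{h_1}$ takes at most $\ell^{h\eta}$ values on the degenerate $\xi$. By Lemma~\ref{lem:theta}(3), the homomorphism sending $\xi$ to this class has image of order at least $\ell^{(h-O(\Delta+1))s'_m}$.
\end{proof}

\begin{prop}\label{prop:step}
Let $6<h\le m$, $k=m+h\le\theta\log n$, $0\le\Delta<h$, and $1\le U'\le U=O(N)$. The probability that
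\[
s_{m-h}\le U,\qquad s_k\ge U',\qquad s'_k\ge U',
\]
and that $Z_k(g)$ contains a $\Delta$-large element, is at most
\[
2\ell^{\,h(U+\eta-2U')+C_0(\Delta+1)U'}+\exp(-n^{1/6}).
\]
\end{prop}

\begin{proof}
We may assume $h\ge C_0(\Delta+1)$. Fix a value $\dd$ with $s_{m-h}\le U$ and $s'_m\ge U'$. For each of the at most $\ell^{hU}$ $\Delta$-large classes in the image of $Z_m$ in $\LL/\ell^h$, choose a representative $c\in Z_m$. The integral
\[
\int_{Y_m}\psi(\Theta_g(\ell c,\xi))\,d\xi
\]
is $0$ or $1$. By Lemma~\ref{lem:theta}(1), it is $1$ if the class of $c$ comes from $Z_k(g)$. By Proposition~\ref{prop:equi} and Lemma~\ref{lem:degenerate}, the probability that this happens and $\dd(g)=\dd$ is at most
\[
\Pr(\dd(g)=\dd)\,\ell^{h\eta-(h-C_0(\Delta+1))U'}+\exp(-n^{1/5}).
\]
Sum over $c$ and $\dd$. Each $g$ in the event is counted at least $\ell^{hU'}/2$ times, because the classes which are not $\Delta$-large form a proper subgroup of the image of $Z_k(g)$.
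\end{proof}

\subsection{Lowering the rank}
Take $M\subset W$. Put $h_0=\lfloor\theta'\log n\rfloor$, with $\theta'$ small in terms of $\theta$, and assume as we may that $C_0\ge3$. Suppose that outside an exceptional set $\min(s_{m_0},s'_{m_0})\le U$, where $U>\eta$. We start with $m_0=0$ and $U=O(N)$. Put
\[
U'=U-\Bigl\lfloor\frac{U-\eta}3\Bigr\rfloor,\qquad h=\Bigl\lceil3C_0(\eta+1)+\frac{3h_0}{U-\eta}\Bigr\rceil,\qquad m=m_0+h.
\]
Apply Proposition~\ref{prop:step} with $\Delta=0$ to $M$ and to $M'$. A $0$-large element exists as soon as $s_k\ge1$, and the exponent of $\ell$ is at most $-h_0$. So outside a further set of probability $O(\ell^{-h_0})$, the minimum at level $m_0+2h$ is at most $U'-1$.

Each such step multiplies $U-\eta$ by at most $2/3$. After $O(\log\log n)$ steps we reach a level $m_1\le18h_0+O(\log\log n)$ with
\begin{equation}\label{eq:low}
\min(s_{m_1},s'_{m_1})\le\eta
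\end{equation}
outside a set of probability $O(\ell^{-h_0}\log\log n)$.

\subsection{Multiple zeroes}
Suppose $g$ satisfies \eqref{eq:low} and $f_g$ is not minimal for $o$. Then the conclusions of Lemma~\ref{lem:coh}(3) hold. As $W\cong W'$, the valuations of the elementary divisors for $M$ and $M'$ differ by $O(1)$. So $s_{m_2}=\eta=\dim H^1(W_{f_g})$, where $m_2=20h_0$. In other words, no non-zero elementary divisor of the map $\mathcal A$ evaluating $Z$ on the relations is divisible by $\ell^{m_2}$.

For $M[\varepsilon]$ the corresponding map has the form $\left(\begin{smallmatrix}\mathcal A&0\\ \mathcal A_1&\mathcal A\end{smallmatrix}\right)$. Let $Z_*$ be a complement to $\ker\mathcal A$ in $Z$. On $Z_*\oplus Z_*$ the map has a left inverse with denominator $\ell^{2m_2-2}$. Hence $s_{2m_2}\le2\eta$ for $M[\varepsilon]$. On the other hand, $H^1$ has dimension $2\eta$ for $\widetilde W_{f_g}$, which is isomorphic to its dual.

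Take $c\in\ker\mathcal A$ primitive in $\LL$. It lifts rationally, so $\mathcal A_1c\in\mathcal A(Z\otimes\Q_\ell)$, and therefore $\ell^{m_2}\mathcal A_1c\in\mathcal AZ$. Thus $\ell^{m_2}c$ lifts to an $m_2$-large cocycle with values in $M[\varepsilon]$ which kills $R_g$.

Apply Proposition~\ref{prop:step} to $M[\varepsilon]$, with
\[
U=U'=2\eta,\qquad \Delta=m_2,\qquad h=\lceil2C_0(m_2+1)\rceil+h_0,\qquad m=2m_2+h.
\]
This is allowed for small $\theta'$. It shows that such $g$ have probability $O(\ell^{-h_0})$. Together with Lemma~\ref{lem:good}, this proves Theorem~\ref{thm:main}. \qed

\subsection{Proof of Theorem~\ref{thm:primepower}}
Take $\wt=1$, and let $\EE$ be either all non-zero residues or $\{1\}$. Every $d_o$ is a prime power and $1\in\EE_0$, so Theorem~\ref{thm:main} applies to every orbit. \qed

\subsection{Proof of Theorem~\ref{thm:genus}}
Let $\EE$ consist of all non-zero residues, with $\wt(x)=d-\gcd(x,d)$. By the Riemann--Hurwitz formula, $\hgt(f)$ differs by a constant from twice the genus of $F(f^{1/d})$. If $\ell$ is the least prime factor of $d$ and $d_1=d/\ell$, then $\EE_0$ consists of the non-zero multiples of $d_1$. So Theorem~\ref{thm:main} applies whenever $d_o\nmid d_1$. This includes (1).

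We prove (2) by induction on $d$. There is an $f_1$ which is admissible and minimal for the exponent $d_1$ and the classes $u_v$ modulo $d_1$-th powers; for $d_1=1$ there is no condition. By weak approximation choose $y$, with a simple zero at a place outside $S$ where $f_1$ is a unit, such that $f_0=f_1y^{d_1}$ has the local classes $u_v$. Then $f_0$ is admissible for $d$.

By Lemma~\ref{lem:lower}, a positive proportion of $\FF(n)$ lies in $f_0F^{\times d_1}$. All these $f$ are minimal for the orbits with $d_o\mid d_1$, and almost all of them are minimal for the other orbits. \qed

\section{Application to elliptic curves}\label{s:elliptic}

We prove Theorem~\ref{thm:elliptic}. Let $\rho$ be the first cohomology of $E$, which is geometrically irreducible because $E$ is not isotrivial, and take $s_0=1$.

In (1), $-1$ is not a power of $q$ modulo $\ell$, so no orbit $o\ne\{0\}$ has $o=-o$. All $\nu_o(f)$ vanish, and Theorem~\ref{thm:primepower} shows that the analytic rank is almost always unchanged. The Mordell--Weil rank cannot drop in an extension, and it is at most the analytic rank \cite{Tate}. This gives the last assertion of (1).

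In (2), apply Theorem~\ref{thm:primepower} with $d=2$ to each choice of local classes satisfying the splitting conditions. For almost all $f$, the analytic rank over $F(\sqrt f)$ exceeds that over $F$ by at most $1$, so it is at most $2$. The local root numbers over the split places cancel in pairs, and the one over $\infty$ is $-1$, as in \cite[\S11]{U}. So the analytic rank is odd, and equals $1$. \qed

\end{document}
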